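# First-order quantum phase transitions in the presence of quenched disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aizenman, Greenblatt and Lebowitz proved that quenched disorder rounds the first-order transitions of quantum lattice systems in dimensions $d\le2$. The Imry–Ma argument predicts that such transitions survive weak disorder when $d\ge3$. We prove this, for ground states and at low temperatures, for every weak random local quantum perturbation of a classical Hamiltonian which penalizes domain walls. The phases need not be related by a symmetry, they may be gapless, and the particles may be fermions. As applications, we obtain spontaneous magnetization in the ground state of the transverse-field Ising model in a random field, and a first-order transition between the charge-ordered and Mott phases of the disordered extended Hubbard model.

The proof shifts the disorder between two independent layers and controls the resulting change of free energy by chaining. It uses neither a path integral nor a cluster expansion.

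## 1. Introduction

**Disordered quantum lattice systems.** A basic example of a quantum system with quenched disorder is the transverse-field Ising model in a random field,
$$H=-\sum_{\langle x,y\rangle}Z_xZ_y-\lambda\sum_xX_x-\sum_x(\xi_x+h)Z_x. \tag{1.1}$$
Here $X_x,Z_x$ are Pauli matrices, the first sum is over nearest neighbors, and the $\xi_x$ are independent and identically distributed. We study a general class of systems containing this one.

Let $\Lambda=(\mathbb Z/N\mathbb Z)^d$, with $N$ a power of two, and write $B_x:=x+\{-1,0,1\}^d$. Each site carries a Hilbert space
$$\mathcal K=\bigoplus_{b\in S}\mathcal K_b$$
of finite dimension $q$, split into nonzero orthogonal subspaces indexed by a set $S$ of *labels*. The *configurations* $\sigma\in S^\Lambda$ then index orthogonal subspaces of $\mathcal K^{\otimes\Lambda}$, and we identify functions of $\sigma$ with operators. We single out $m\ge2$ of the labels, denote them $1,\dots,m$, and call them *phases*. A site $x$ is *$s$-correct*, for a phase $s$, if $\sigma\equiv s$ on $B_x$. It is *incorrect* if it is not $s$-correct for any phase $s$.

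The Hamiltonian, with field $h\in\mathbb R^{m-1}$, is
$$H:=\sum_{x\in\Lambda}\big(\Phi_x(\sigma)-h\cdot z(\sigma_x)+\eta_x\big). \tag{1.2}$$
We make the following assumptions.

* **(A1) Domain walls.** The $\Phi_x$ are the translates of one function of the labels in $B_0$. We have $\Phi_x=0$ if $x$ is correct and $1\le\Phi_x\le M$ if $x$ is incorrect.
* **(A2) Order parameter.** The function $z:S\to\mathbb R^{m-1}$ is such that $z(1),\dots,z(m)$ are affinely independent.
* **(A3) Disorder.** Each $\eta_x$ is a random self-adjoint operator acting on the sites of $B_x$. The $\eta_x$ are independent and, up to translation, identically distributed, with $\mathbb E\exp(\|\eta_x\|^2/\varepsilon^2)\le2$.

The $\eta_x$ need not be centered, and need not commute with the labels or with each other. They thus account for both the quantum fluctuations and the randomness. We also allow $\mathcal K$ to be a fermionic Fock space, in which case the $\eta_x$ and the projections onto the $\mathcal K_b$ are assumed even.

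**First-order transitions.** The quenched free energy at temperature $T\ge0$ is
$$f(h):=\lim_{N\to\infty}f_N(h),\qquad f_N(h):=\frac1{|\Lambda|}\,\mathbb E\big[-T\log\operatorname{Tr}e^{-H/T}\big].$$
At $T=0$ the expression in brackets is read as the lowest eigenvalue of $H$, and the Gibbs state $\langle\cdot\rangle$ as the normalized projection onto the ground space. The limit exists by the usual decomposition into cubes, and $f$ is concave. A *first-order transition* is a point at which $f$ is not differentiable. At $T=0$ it is called a first-order *quantum* phase transition.

Aizenman, Greenblatt and Lebowitz [GAL09, AGL12] showed that in dimensions $d\le2$ an order parameter coupled to a random field cannot jump, at any $T\ge0$, under a regularity condition on the law of the field. Their theorem leaves open the complementary half of the Imry–Ma prediction.

**Question 1.1.** Do first-order quantum phase transitions survive weak quenched disorder in dimensions $d\ge3$?

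A quantum ground state is often compared to a classical system in $d+1$ dimensions. That comparison is of little help here. The disorder is constant along the additional direction, so classical results for independent disorder do not apply, and in general the space-time weights are not even positive.

**Persistence result.** The following is our main result.

**Theorem 1.2.** *Let $d\ge3$. There exist $\varepsilon_0,C>0$, depending only on $d,q,M,z$, such that the following holds under (A1)–(A3) when $0\le T\le\varepsilon\le\varepsilon_0$. There is a unique $h^*\in\mathbb R^{m-1}$ for which there exist vectors $p_1,\dots,p_m$ with $|p_s-z(s)|\le C\varepsilon$ and*
$$f(h)\le f(h^*)-p_s\cdot(h-h^*)\qquad\text{for all }h\in\mathbb R^{m-1}\text{ and }1\le s\le m. \tag{1.3}$$
*Moreover, $|h^*|\le C\varepsilon$. In particular, the system has a first-order transition at $h^*$, at which all $m$ phases coexist.*

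Three comments are in order.

1. The order parameter jumps at $h^*$. Indeed, let $p$ be a limit point, as $N\to\infty$, of $\mathbb E\langle z(\sigma_0)\rangle$ at the field $h$. Concavity gives $p\cdot(h-h^*)\ge f(h^*)-f(h)$, so that
$$p\cdot(h-h^*)\ge\max_s\,p_s\cdot(h-h^*). \tag{1.4}$$
2. The spaces $\mathcal K_s$ may have dimension greater than one. Inside a phase the system is then governed by the compression of $\sum_x\eta_x$, which, apart from its overall scale, is arbitrary. A phase may be a Heisenberg antiferromagnet or an interacting disordered Fermi gas, for instance. We need no information on its spectrum or its correlations.
3. The assumption $d\ge3$ serves only to control the randomness. If the $\eta_x$ are deterministic then the theorem and its proof hold for all $d\ge2$.

**Two examples.** For the model (1.1), symmetry locates the transition.

**Corollary 1.3.** *For $d\ge3$ there exist $\varepsilon_0,C>0$ such that the following holds. In (1.1), let $\xi_0$ have a symmetric law with $\mathbb Ee^{\xi_0^2/\varepsilon^2}\le2$, and let $|\lambda|,T\le\varepsilon\le\varepsilon_0$. Then $\liminf_N\mathbb E\langle Z_0\rangle\ge1-C\varepsilon$ for every $h>0$.*

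Our second example is the extended Hubbard model in a random potential,
$$H=-t\sum_{\langle x,y\rangle,\alpha}\big(c^\dagger_{x\alpha}c_{y\alpha}+c^\dagger_{y\alpha}c_{x\alpha}\big)+\frac U2\sum_x(n_x-1)^2+\sum_{\langle x,y\rangle}(n_x-1)(n_y-1)+\sum_x\xi_xn_x, \tag{1.5}$$
where $\alpha\in\{\uparrow,\downarrow\}$ and $n_x=\sum_\alpha c^\dagger_{x\alpha}c_{x\alpha}$. At strong coupling it is expected to pass discontinuously, as $U$ grows, from a checkerboard of empty and doubly occupied sites to a Mott phase with one electron per site [H84]. No symmetry relates these phases, and the Mott phase is expected to be gapless.

**Corollary 1.4.** *For $d\ge3$ there exist $\varepsilon_0,C>0$ such that the following holds. In (1.5), let the $\xi_x$ be independent and identically distributed with $\mathbb Ee^{\xi_0^2/\varepsilon^2}\le2$, and let $|t|,T\le\varepsilon\le\varepsilon_0$. Then there is $U_c$ with $|U_c-2d|\le C\varepsilon$ such that*
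$$\liminf_N\mathbb E\langle(n_0-1)^2\rangle\ge1-C\varepsilon\ \text{ if }U<U_c,\qquad\limsup_N\mathbb E\langle(n_0-1)^2\rangle\le C\varepsilon\ \text{ if }U>U_c.$$

### 1.1. Background

**1.1.1. Rounding in low dimensions.** The comparison of the bulk fluctuations of the disorder with the cost of a domain wall goes back to Imry–Ma [IM75], and to Imry–Wortis [IW79] for general first-order transitions. Rounding in $d\le2$ was proved for classical systems by Aizenman–Wehr [AW90], and for quantum systems in [GAL09, AGL12]. For the physics of the quantum problem, see Senthil [S98] and Goswami–Schwab–Chakravarty [GSC08].

**1.1.2. Order in classical disordered systems.** Long-range order in the random-field Ising model for $d\ge3$ is due to Imbrie [I85] and Bricmont–Kupiainen [BK88]. Ding–Zhuang [DZ24] gave a short proof which flips the spins and the field together and then applies the coarse graining of Fisher–Fröhlich–Spencer [FFS84]. The method has been extended to other classical models with a suitable symmetry [CZLZ25, JKK26]. Bassan–Gilboa–Peled [BGP23] replaced the flip by shifts of the disorder, in order to localize interfaces. Their argument is our starting point.

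**1.1.3. Order in quantum systems.** Without disorder, Pirogov–Sinai theory [PS75, Z84] was extended to quantum perturbations by Borgs–Kotecký–Ueltschi [BKU96] and Datta–Fernández–Fröhlich [DFF96]. For fermions see also [BK00]. These expansions concern non-degenerate classical ground states. Degenerate phases were treated by Fröhlich–Rey-Bellet–Ueltschi [FRU01], at temperatures which are high compared with the quantum perturbation. We do not know of an earlier proof of Corollary 1.4 at $T=0$, even for $\xi\equiv0$.

Yin–Lucas [YL24] prove symmetry breaking in certain gapless magnets, including random-bond Ising models, under perturbations which preserve the symmetry exactly. A random field does not preserve it.

### 1.2. Overview of the proof

In [BGP23], a wall of an interface is removed by shifting the disorder in the columns which the wall surrounds. The shift preserves the law of the disorder, so the change in the ground energy is centered and concentrated. Chaining then controls this change for all walls at once.

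Our systems have no direction along which to shift, and no symmetry between the phases. We therefore supply a second layer of disorder, independent of the first, and shift between the two layers.

**1.2.1. Restricted ensembles.** For a scale $\ell$ and a phase $s$, we restrict the system to configurations in which all droplets in a sea of $s$ have diameter less than $\ell$. This is in the spirit of Zahradník's metastable ensembles [Z84]. Let $f^s_\ell$ be the resulting free energy per site. Walls of diameter at least $\ell$ cut any configuration into regions occupied by such ensembles.

**1.2.2. Shifts and chaining.** To bound from below the free energy of phase $s$ in a region $D$, we move $D$, together with its disorder, into a system which is in phase $s$ everywhere and carries the second layer of disorder. No wall surrounds $D$ there. It follows that the free energy of $D$ is at least $f^s_\ell|D|$, up to a small boundary term and the change of free energy caused by the shift. The latter is bounded by chaining.

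**1.2.3. Measuring the walls.** A quantum state has no definite walls. We measure only those of diameter at least $\ell$. This disturbs the energy in proportion to $\varepsilon$ times the amount of walls of diameter at least $\ell/4$. We obtain a recursion over scales, which forces the density of large walls to decay as a high power of $\ell$.

**1.2.4. Tuning the field.** The recursion requires the $f^s_\ell$ to be nearly equal. In return, it shows that they change little from one scale to the next. Brouwer's theorem then yields a field at which they are nearly equal on all scales.

### 1.3. Reader's guide

Section 2 fixes notation and collects entropy inequalities. Section 3 introduces contours and restricted ensembles. Section 4 states the main technical result, Theorem 4.1, and deduces Theorem 1.2 from it. Sections 5 and 6 treat shifts of the disorder and the chaining argument, and Section 7 proves Theorem 4.1. The corollaries are derived in Section 8, and Section 9 lists open problems.

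## 2. Notation, conventions and entropy inequalities

Distances and diameters refer to the $\ell^\infty$ metric. Sites are *adjacent* if they are at distance one, and connectivity refers to this adjacency. For $D\subset\Lambda$ we write:

* $\partial D$ for the set of sites outside $D$ which are adjacent to $D$;
* $D^\circ:=\{x:B_x\subset D\}$;
* $D^{(r)}$ for the set of sites within distance $r$ of $D$.

The letters $C,c$ denote positive constants which depend only on $d,q,M,z$ and may change from line to line. We set $a:=d+1$. Note that (A3) implies $\mathbb E\|\eta_x\|\le\varepsilon$ and $\mathbb Ee^{\|\eta_x\|/\varepsilon}\le3$.

A *state* $\rho$ is a density matrix, $\rho_D$ is its marginal on $D$, and $\mathsf S(\rho):=-\operatorname{Tr}\rho\log\rho$. The functional
$$\mathcal F(\rho):=\operatorname{Tr}\rho H-T\,\mathsf S(\rho)$$
is minimized by the Gibbs state, and its minimum is the free energy. We use that $\mathsf S$ is additive on products and subadditive in general, as well as two further standard facts.

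First, let $(P_\tau)$ be orthogonal projections summing to the identity. Set $\pi_\tau:=\operatorname{Tr}\rho P_\tau$ and, when $\pi_\tau>0$, set $\rho^\tau:=P_\tau\rho P_\tau/\pi_\tau$. A measurement does not decrease entropy, so
$$\mathsf S(\rho)\le\sum_\tau\pi_\tau\mathsf S(\rho^\tau)-\sum_\tau\pi_\tau\log\pi_\tau. \tag{2.1}$$
Second, we have a version of Shearer's inequality:
$$\sum_{y\in\Lambda}\mathsf S(\rho_{D+y})\ge|D|\,\mathsf S(\rho). \tag{2.2}$$
To see this, order the sites. By strong subadditivity [LR73], $\mathsf S(\rho_{D+y})$ is at least the sum, over $x\in D+y$, of the conditional entropy of $x$ given all earlier sites of $\Lambda$. Each $x$ lies in exactly $|D|$ translates.

In the fermionic case all states below are even. Marginals are then restrictions to the local algebras, products of even states on disjoint sets are well defined, and the above entropy inequalities remain valid [AM03]. The proofs need no other change.

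Let $\mathcal G_\ell$ be the family of subsets of $\Lambda$, including the empty set, all of whose components have at least $\ell$ sites.

**Lemma 2.1.** *There is $C_0$ such that for all $\ell\ge1$,*
$$\sum_{\Gamma\in\mathcal G_\ell}e^{-C_0|\Gamma|}\le\exp(e^{-\ell}|\Lambda|),\qquad\mathbb E\max_{\Gamma\in\mathcal G_\ell}\Big(\sum_{x\in\Gamma^{(3)}}\|\eta_x\|-C\varepsilon|\Gamma|\Big)\le\varepsilon e^{-\ell}|\Lambda|.$$

*Proof.* A given site lies in at most $C^n$ connected sets of size $n$. The first sum is therefore at most $(1+\sum_{n\ge\ell}C^ne^{-C_0n})^{|\Lambda|}$, which proves the first bound for large $C_0$. By Jensen's inequality the expectation is at most $\varepsilon\log\sum_{\Gamma}3^{7^d|\Gamma|}e^{-C|\Gamma|}$, and the first bound applies. ∎

## 3. Contours and restricted ensembles

Throughout this section, $\ell$ is an integer with $1\le\ell\le N/100$.

### 3.1. Restricted ensembles

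Let $U^s(\sigma)$ be the set of sites which are not $s$-correct. For $D\subset\Lambda$ define
$$\Omega^s_\ell(D):=\{\sigma:\ U^s(\sigma)\subset D\text{ and all components of }U^s(\sigma)\text{ have diameter}<\ell\}.$$
Changing some labels to $s$ can only shrink $U^s(\sigma)$, and so preserves $\Omega^s_\ell(D)$.

Let $\mathcal H^s_\ell(D)\subset\mathcal K^{\otimes D}$ be the sum of the subspaces indexed by $\sigma|_D$, over $\sigma\in\Omega^s_\ell(D)$. Set
$$H^s_D:=\sum_{x\in D}\big(\Phi_x-h\cdot z(\sigma_x)\big)+\sum_{x\in D^\circ}\eta_x,$$
where labels outside $D$ are read as $s$. Let $F^s_\ell(D)$ be the minimum of $\operatorname{Tr}\rho H^s_D-T\mathsf S(\rho)$ over the states supported in $\mathcal H^s_\ell(D)$. It depends only on $(\eta_x)_{x\in D}$.

For $D=\Lambda$ the minimum is attained by the Gibbs state $\rho^s_\ell$ of the compression of $H$ to $\mathcal H^s_\ell(\Lambda)$. This state is covariant under translations of the disorder. We set
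$$f^s_\ell:=\frac{\mathbb EF^s_\ell(\Lambda)}{|\Lambda|},\qquad\Delta_\ell:=\max_{s,s'}|f^s_\ell-f^{s'}_\ell|.$$
The quantity $f^s_\ell$ is continuous in $h$, non-increasing in $\ell$, and at least $f_N$.

The set $\Omega^s_1(\Lambda)$ contains only the constant configuration. Hence
$$f^s_1=-h\cdot z(s)+b_s,\quad\text{where }|b_s|\le C\varepsilon\text{ and }b_s\text{ does not depend on }h. \tag{3.1}$$
Since $\Phi_x\ge0$ and $T\le\varepsilon$, it follows that $|f^s_\ell|\le C(\varepsilon+|h|)$ for all $\ell$.

### 3.2. Erasing small contours

A *contour* of $\sigma$ is a component of the set of incorrect sites. A site whose neighbors are all correct is itself correct, so contours have diameter at least one. A contour is *small* if its diameter is less than $\ell$, and *large* otherwise. We write $\Gamma_\ell(\sigma)\in\mathcal G_\ell$ for the union of the large contours.

A small contour lifts to $\mathbb Z^d$, and its *hull* is obtained by adding to it the finite components of its complement. We use two standard facts of lattice topology (see [T13] and [FV17, Chapter 7]). The boundary $\partial A$ of a hull $A$ is connected. Two hulls are either nested or at distance at least two.

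The sites of $\partial A$ are correct, and adjacent correct sites have the same phase, so $\partial A$ has a single phase. Let $\sigma^\ell$ be obtained from $\sigma$ by filling each maximal hull of a small contour with the phase of its boundary. Let $D^s_\ell(\sigma)$ be the set of $s$-correct sites of $\sigma^\ell$.

**Lemma 3.1.** *Write $\Gamma=\Gamma_\ell(\sigma)$ and $D^s=D^s_\ell(\sigma)$.*

1. *The set of incorrect sites of $\sigma^\ell$ is $\Gamma$, and $\sigma^\ell=\sigma$ on $\Gamma$. The sets $\Gamma,D^1,\dots,D^m$ partition $\Lambda$, and $\partial D^s\subset\Gamma$. If $\Gamma\neq\emptyset$ then $\sigma^\ell$ is determined by $\Gamma$ and $\sigma|_\Gamma$.*
2. *We have $\sigma\equiv s$ on $\partial D^s$. The configuration equal to $\sigma$ on $D^s$ and to $s$ elsewhere lies in $\Omega^s_\ell(D^s)$.*
3. *If $\sigma\in\Omega^s_\ell(\Lambda)$ then all contours are small and their hulls cover $U^s(\sigma)$.*
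4. *If $\ell\ge16$ and $x\notin\Gamma_{\ell/4}(\sigma)^{(3)}$, then changing $\sigma$ on $B_x$ does not change $\sigma^\ell$.*

*Proof.* Filling a hull $A$ makes its sites correct. It changes no label in $B_y$ for $y\in\partial A$, since these labels already equal the phase of $\partial A$. Thus the status of the sites outside $A$ is unaffected. A large contour avoids $\partial A$ and cannot lie inside $A$, so it is at distance at least two from $A$.

This proves the first two sentences of (1). For the third, $\sigma^\ell$ is constant on each component of $\Lambda\setminus\Gamma$, and takes the same value at the adjacent sites of $\Gamma$.

By the same observations, $\sigma=\sigma^\ell=s$ on $\partial D^s$ and at the sites of $D^s$ adjacent to $\Gamma$. The sites of $D^s$ which are not $s$-correct for $\sigma$ lie in maximal hulls. These are pairwise non-adjacent and have diameter less than $\ell$. This proves (2).

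In (3), every contour lies in a component of $U^s(\sigma)$ and so is small. Hence $\sigma^\ell$ is a constant $s'$, and the sites outside the hulls are $s'$-correct for $\sigma$. These sites form a connected set, because paths can be rerouted along the boundaries of maximal hulls. That set comes within distance $\ell$ of every site, so its diameter exceeds $\ell$. It therefore cannot be contained in $U^s(\sigma)$, and $s'=s$.

For (4), let $\sigma'=\sigma$ off $B_x$. Sites at distance at least $3$ from $x$ have the same status in both configurations. So the contours at distance at least $4$ from $x$ are the same for both. Any other contour of $\sigma'$ is contained in the union of $\{x\}^{(3)}$ with the contours of $\sigma$ meeting $\{x\}^{(3)}$. This union has diameter less than $6+\ell/2\le\ell$.

Thus $\Gamma$ and the labels on it are unchanged, and we conclude by (1) if $\Gamma\ne\emptyset$. If $\Gamma=\emptyset$ then $\sigma^\ell$ and $(\sigma')^\ell$ are constant. They agree at sites at distance $10\ell$ from $x$, where the labels and the covering hulls are the same. ∎

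## 4. The cost of large contours and a deduction of Theorem 1.2

### 4.1. The main inequality

We use the scales $\ell_k:=4^k$ for $0\le k\le K$, where $K$ is the largest integer with $100\,\ell_K^{\,a}\le N$. In subscripts we write $k$ in place of $\ell_k$.

A *random state* is a state $\rho$ on $\Lambda$ which depends measurably on the disorder. For such a state we set
$$\mathsf f(\rho):=\frac{\mathbb E\,\mathcal F(\rho)}{|\Lambda|},\qquad w_k(\rho):=\frac{\mathbb E\operatorname{Tr}\rho\,|\Gamma_k|}{|\Lambda|},\qquad\theta^s_k(\rho):=\sum_{s'\ne s}\frac{\mathbb E\operatorname{Tr}\rho\,|D^{s'}_k|}{|\Lambda|},$$
and $w_{-1}:=0$. So $w_k$ is the density of large contours, and $\theta^s_k\le1$ is the density of the phases other than $s$. We call the scale $k$ *$\delta$-clean* if
$$\mathbb E\operatorname{Tr}\rho^s_k\,|U^s|\le\delta|\Lambda|\qquad\text{for every phase }s.$$

**Theorem 4.1.** *Let $d\ge3$. There exist $\delta,C_1>0$, depending only on $d,q,M,z$, such that the following holds. Suppose that $T\le\varepsilon\le\delta$, that $|h|\le\delta$, and that the scale $k\le K$ is $\delta$-clean. Then for every random state $\rho$ and every phase $s$,*
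$$\mathsf f(\rho)\ge f^s_k-\theta^s_k(\rho)\Delta_k+\tfrac12w_k(\rho)-C_1\varepsilon\big(w_{k-1}(\rho)+\ell_k^{-a}\big). \tag{4.1}$$

The theorem is proved in Section 7.

### 4.2. Deduction of Theorem 1.2

Fix a large $N$ and put $u_k:=8C_1\varepsilon\ell_k^{-a}$. We take $\varepsilon_0$ small, independently of $N$.

**Choice of the field.** Let $g_k(h):=(f^s_k-f^m_k)_{s<m}\in\mathbb R^{m-1}$. For a vector $v$, let $[v]_k$ be obtained by truncating each coordinate to $[-u_k/2,u_k/2]$. Consider the map
$$G(h):=g_0(h)+\sum_{k=0}^{K-1}\big[g_{k+1}(h)-g_k(h)\big]_k.$$
By (3.1) and (A2), $g_0$ is an invertible affine map. The sum is continuous, and its coordinates are bounded by $u_0$. Brouwer's fixed point theorem gives $h_N$ with $G(h_N)=0$ and $|h_N|\le C\varepsilon\le\delta$. We work at this field until the last step.

**Induction on the scale.** We prove the following for $0\le k\le K$.

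> $(\mathrm P_k)$ For $j\le k$ the scale $j$ is $C_2\varepsilon$-clean, and for $j<k$ we have $\|g_{j+1}-g_j\|_\infty\le u_j/2$.

Here $C_2:=80\cdot4^dC_1$, and we assume $C_2\varepsilon_0\le\min\{\delta,1/8\}$. The statement $(\mathrm P_0)$ is trivial.

Assume $(\mathrm P_k)$. The first $k$ truncations in $G$ then have no effect. So for $j\le k$ we have $g_j=-\sum_{i\ge j}[g_{i+1}-g_i]_i$, and hence $\Delta_j\le2u_j$.

We claim that every random state with $\mathsf f(\rho)\le f^s_k$ satisfies
$$w_j(\rho)\le5u_j\quad\text{for }j\le k,\qquad\qquad\mathsf f(\rho)\ge f^s_k-\big(2\theta^s_k(\rho)+\tfrac14\big)u_k. \tag{4.2}$$
Suppose that $w_{j-1}\le5\cdot4^au_j$, as is the case for $j=0$. For small $\varepsilon_0$ this gives
$$C_1\varepsilon(w_{j-1}+\ell_j^{-a})\le u_j/4.$$
Since $\mathsf f(\rho)\le f^s_j$, inequality (4.1) at the scale $j$ yields $\frac12w_j\le2u_j+u_j/4$. The first part of (4.2) follows by induction on $j$. The second part is then (4.1) at the scale $k$.

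Now let $k<K$. We apply (4.2) to $\rho=\rho^s_{k+1}$, for which $\mathsf f(\rho)=f^s_{k+1}\le f^s_k$. All contours in this state have diameter less than $\ell_{k+1}$. A contour with diameter in $[\ell_j,\ell_{j+1})$ has a hull of at most $\ell_{j+1}^d$ sites. The mean density of the union of all hulls is therefore at most
$$\sum_{j\le k}\ell_{j+1}^d\,w_j(\rho)\le40\cdot4^dC_1\varepsilon\sum_{j\ge0}\ell_j^{-1}\le C_2\varepsilon.$$
By Lemma 3.1(3) this union covers $U^s$, so the scale $k+1$ is $C_2\varepsilon$-clean.

The union also covers $D^{s'}_k$ for $s'\neq s$, because a site outside all hulls is $s$-correct and remains so when contours are erased. Thus $\theta^s_k(\rho)\le1/8$, and (4.2) gives
$$0\le f^s_k-f^s_{k+1}\le u_k/2.$$
As this holds for every $s$, we have proved $(\mathrm P_{k+1})$.

**Conclusion.** Apply (4.2) with $k=K$ to the unrestricted Gibbs state. This gives $f^s_K(h_N)\le f_N(h_N)+3u_K$ for every $s$.

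Let $p_{s,N}:=\mathbb E\operatorname{Tr}\rho^s_Kz(\sigma_0)$. Since the scale $K$ is clean, $|p_{s,N}-z(s)|\le C\varepsilon$. Using the same $\rho^s_K$ as a trial state at an arbitrary field $h$, we find
$$f_N(h)\le f_N(h_N)+3u_K-p_{s,N}\cdot(h-h_N).$$
The $f_N$ are uniformly Lipschitz, and $u_K\to0$ as $N\to\infty$. Passing to a subsequence along which $h_N$ and the $p_{s,N}$ converge proves (1.3).

For uniqueness, suppose that $h'$ and vectors $p'_s$ have the same property. Adding the two versions of (1.3) gives $(p'_{s'}-p_s)\cdot(h'-h^*)\ge0$ for all $s,s'$. Hence
$$|(z(s)-z(s'))\cdot(h'-h^*)|\le C\varepsilon|h'-h^*|\qquad\text{for all }s,s'.$$
By (A2), this forces $h'=h^*$ when $\varepsilon_0$ is small. ∎

## 5. Shifts of the disorder

In Sections 5–7 we fix a scale $\ell=\ell_k$ and work under the hypotheses of Theorem 4.1, with $\delta\le1$ still to be chosen. The constants $C$ do not depend on $\delta$. In Sections 5 and 6 we also fix a phase $s$ and abbreviate $F=F^s_\ell$.

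### 5.1. The shifted disorder

Let $\eta'$ be an independent copy of $\eta$, thought of as a second layer. For $D\subset\Lambda$ define the *shifted disorder*
$$\eta^D_x:=\begin{cases}\eta_x&x\in D,\\ \eta'_x&x\notin D.\end{cases}$$
It has the same law as $\eta$. The change of free energy caused by the shift, averaged over the second layer, is
$$\Psi^s(D):=\mathbb E\big[F(\Lambda;\eta^D)-F(\Lambda;\eta')\,\big|\,\eta\big]=\mathbb E\big[F(\Lambda)\,\big|\,(\eta_x)_{x\in D}\big]-\mathbb EF(\Lambda).$$
It plays the role of the energy gap of a shift in [BGP23]. Conditional expectations of this form also appear in [AW90].

We need the following two results.

**Proposition 5.1.** *Almost surely, for every $D\subset\Lambda$,*
$$F(D)\ge f^s_\ell|D|+\Psi^s(D)-C\delta|\partial D|-\sum_{x\in(\partial D)^{(1)}}\|\eta_x\|.$$

**Proposition 5.2.** *Let $d\ge3$. Taking the maximum over all pairs $(D,\Gamma)$ with $\Gamma\in\mathcal G_\ell$ and $\partial D\subset\Gamma$, we have*
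$$\mathbb E\max_{(D,\Gamma)}\big(|\Psi^s(D)|-C\varepsilon|\Gamma|\big)\le C\varepsilon\ell^{-a}|\Lambda|.$$

Proposition 5.2 is proved in Section 6. It is the only place where $d\ge3$ is used. It is trivial for deterministic $\eta$, since then $\Psi^s\equiv0$.

### 5.2. Filling a region with a given phase

**Lemma 5.3.** *For every $D\subset\Lambda$ we have $\mathbb EF(D)\le f^s_\ell|D|+C\delta|\partial D|$.*

*Proof.* Let $\rho=\rho^s_\ell$. Take as a trial state the product of $\rho_{D^\circ}$ with the normalized projection onto $\mathcal K_s$ at each site of $D\setminus D^\circ$. Its configurations arise from elements of $\Omega^s_\ell(\Lambda)$ by setting all labels outside $D^\circ$ to $s$. It is therefore supported in $\mathcal H^s_\ell(D)$.

By translation covariance,
$$f^s_\ell=e-\frac{T\,\mathbb E\mathsf S(\rho)}{|\Lambda|},\qquad e:=\mathbb E\operatorname{Tr}\rho\big(\Phi_0-h\cdot z(\sigma_0)+\eta_0\big)\ge-C\delta.$$
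Each site $x$ with $B_x\subset D^\circ$ contributes exactly $e$ to the mean energy of the trial state.

There are at most $C|\partial D|$ other sites in $D$. Such a site can be incorrect in the modified configuration only if it was not $s$-correct in the original one. Since the scale is $\delta$-clean, it contributes at most $M\delta+C|h|+\varepsilon\le C\delta$. The mean energy is thus at most $e|D|+C\delta|\partial D|$.

By (2.2) and translation covariance, the mean entropy of the trial state is at least $|D^\circ|\,\mathbb E\mathsf S(\rho)/|\Lambda|$. The lemma follows, because $|D\setminus D^\circ|\le C|\partial D|$ and $T\mathsf S(\rho)/|\Lambda|\le\delta\log q$. ∎

*Proof of Proposition 5.1.* Let $D':=\Lambda\setminus(D\cup\partial D)$. Form the product of a minimizer for $F(D;\eta)$, a minimizer for $F(D';\eta')$, and the normalized projection onto $\mathcal K_s$ at each site of $\partial D$.

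The sets $D$ and $D'$ are not adjacent, so this state is supported in $\mathcal H^s_\ell(\Lambda)$. All sites of $\partial D$ are $s$-correct in it, so no domain wall is created. The only perturbation terms of $H$ not present in $H^s_D$ or $H^s_{D'}$ are those indexed by $(\partial D)^{(1)}$. Hence
$$F(\Lambda;\eta^D)\le F(D;\eta)+F(D';\eta')+C|h||\partial D|+\sum_{x\in(\partial D)^{(1)}}\|\eta^D_x\|.$$
Average over $\eta'$. The left-hand side becomes $f^s_\ell|\Lambda|+\Psi^s(D)$. On the right-hand side apply Lemma 5.3 to $D'$, noting that $\partial D'\subset\partial D$. It remains to use $|\Lambda|-|D'|=|D|+|\partial D|$ and $|f^s_\ell|\le C\delta$. ∎

## 6. The chaining argument

We now prove Proposition 5.2, writing $\Psi=\Psi^s$. The coarse graining is that of [FFS84], as used in [DZ24, BGP23]. Our sets may have many components, located anywhere in the torus, so we include the enumeration.

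### 6.1. Concentration

Replacing one operator $\eta_x$ by $\tilde\eta_x$ changes $F(\Lambda)$ by at most $\|\eta_x-\tilde\eta_x\|$. For $D'\subset D$, the difference $\Psi(D)-\Psi(D')$ is therefore a sum of martingale differences indexed by $x\in D\setminus D'$. The one indexed by $x$ is bounded by $\|\eta_x\|+\varepsilon$, and so is conditionally sub-Gaussian by (A3).

Passing through $D\cap D'$, we obtain for arbitrary $D,D'$ and $t\in\mathbb R$ that
$$\mathbb E\,e^{t(\Psi(D)-\Psi(D'))}\le e^{Ct^2\varepsilon^2|D\triangle D'|}.$$
Consequently, for any family $\mathcal P$ of pairs $(D,D')$ with $|D\triangle D'|\le v$,
$$\mathbb E\max_{\mathcal P}|\Psi(D)-\Psi(D')|\le C\varepsilon\sqrt{v\log(2|\mathcal P|)}. \tag{6.1}$$

### 6.2. Coarse grainings and their enumeration

Let $n\ge n_0:=\ell^{-a}|\Lambda|$. Let $\mathcal D_n$ consist of the sets $D$ such that $\partial D\subset\Gamma$ for some $\Gamma\in\mathcal G_\ell$ with $|\Gamma|\le n$.

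For $r\in\{1,2,4,\dots,N\}$, partition $\Lambda$ into dyadic cubes of side $r$. Let $D_r$ be the union of the cubes having at least half of their sites in $D$. Thus $D_1=D$ and $D_N\in\{\emptyset,\Lambda\}$.

**Lemma 6.1.** *For $r<N$ and $D\in\mathcal D_n$ we have $|D_r\triangle D_{2r}|\le Cnr$. Moreover, for $r\le N$,*
$$\log\big|\{D_r:D\in\mathcal D_n\}\big|\le C+Cnr^{1-d}\log(er).$$

*Proof.* The case $r=N$ is trivial, so let $r<N$. A *boundary face* of $D_r$ is a face shared by a cube in $D_r$ and a cube outside $D_r$.

The box formed by these two cubes contains at least $r^d/2$ sites of $D$ and at least $r^d/2$ sites of its complement. By the isoperimetric inequality in a box, it contains at least $cr^{d-1}$ sites of $\partial D\subset\Gamma$. So $D_r$ has at most $\nu:=Cnr^{1-d}$ boundary faces, and each belongs to a cube meeting $\Gamma$.

If a cube of side $2r$ has no boundary face in its interior, then $D_r$ and $D_{2r}$ agree on it. This proves the first claim.

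Up to complementation, $D_r$ is determined by its boundary faces. We use the fact that a set of size $J$ has at most $(e(1+J/\nu))^\nu$ subsets of size at most $\nu$, for any real $\nu>0$.

Suppose first that $r^d\ge\ell$. There are $J=d|\Lambda|r^{-d}$ faces in all, and
$$J/\nu\le C|\Lambda|/n\le C\ell^a\le Cr^{ad}.$$
This gives the second claim in this case.

Suppose next that $R:=r^d<\ell$. We first specify the family of cubes of side $R$ which meet $\Gamma$. The set $\Gamma$ has at most $n/\ell$ components. A component with $n'\ge\ell>R$ sites meets a connected family of at most $Cn'/R$ such cubes.

The number of ways to choose one cube for each component is at most $\exp(C(n/\ell)\log(e\ell))$. Given these cubes, the family can be completed in at most $e^{Cn/R}$ ways. Since $\log(e\ell)/\ell\le\log(eR)/R$, the logarithm of the number of families is at most $Cnr^{-d}\log(er)$.

Given the family, the boundary faces are chosen among $J\le CnR^{d-1}$ candidates. Now $J/\nu$ is at most $C$ times a fixed power of $r$, and the claim follows again. ∎

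### 6.3. Proof of Proposition 5.2

Let $Y_n:=\max_{D\in\mathcal D_n}|\Psi(D)|$. We have $\Psi(\emptyset)=0$ and
$$\Psi(D)=\Psi(D_N)+\sum_{r<N}\big(\Psi(D_r)-\Psi(D_{2r})\big),$$
where the sum is over powers of two. By (6.1) and Lemma 6.1,
$$\begin{aligned}\mathbb EY_n&\le C\varepsilon\sqrt{|\Lambda|}+C\varepsilon\sum_{r<N}\sqrt{\min\{nr,|\Lambda|\}\,\big(1+nr^{1-d}\log(er)\big)}\\&\le C\varepsilon\sqrt{|\Lambda|}\log N+C\varepsilon n\sum_rr^{1-d/2}\sqrt{\log(er)}.\end{aligned}$$
The last series converges because $d\ge3$. Also $\sqrt{|\Lambda|}\log N\le Cn_0$, because $\ell^a\le N$. Thus $\mathbb EY_n\le C\varepsilon n$.

Replacing $\eta_x$ by $\tilde\eta_x$ changes every $\Psi(D)$, and hence $Y_n$, by at most $\|\eta_x-\tilde\eta_x\|$. The Efron–Stein inequality gives $\operatorname{Var}Y_n\le C\varepsilon^2|\Lambda|$.

Let $n_i:=2^in_0$, for the at most $C\log N$ indices $i\ge0$ with $n_i\le2|\Lambda|$. Given $(D,\Gamma)$, choose the least $i$ with $n_i\ge|\Gamma|$. Then $n_i\le2|\Gamma|+n_0$, and
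$$|\Psi(D)|\le C\varepsilon(2|\Gamma|+n_0)+\sum_j|Y_{n_j}-\mathbb EY_{n_j}|.$$
The last sum does not depend on $(D,\Gamma)$. Its mean is at most $C\varepsilon\sqrt{|\Lambda|}\log N\le C\varepsilon n_0$. ∎

## 7. Measuring the large contours: proof of Theorem 4.1

For each possible value $\tau$ of $\sigma^\ell$, let $P_\tau$ be the projection onto $\{\sigma:\sigma^\ell=\tau\}$. Let $\Gamma(\tau)$ and $D^s(\tau)$ be the sets of incorrect and of $s$-correct sites of $\tau$. Given a random state $\rho$, define $\pi_\tau$ and $\rho^\tau$ as in (2.1). These depend on the disorder, which is why Lemma 2.1 and Proposition 5.2 were stated for maxima.

### 7.1. The cost of the measurement

The following estimate is in the spirit of the IMS localization formula for Schrödinger operators.

**Lemma 7.1.** *We have*
$$\mathsf f(\rho)\ge\frac1{|\Lambda|}\,\mathbb E\sum_\tau\pi_\tau\mathcal F(\rho^\tau)-C\varepsilon\big(w_k(\rho)+w_{k-1}(\rho)+\ell^{-a}\big).$$

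*Proof.* We begin with the energy. Functions of the labels commute with the $P_\tau$, so only the $\eta_x$ are affected by the measurement.

Let $R_x$ be the projection onto those configurations for which some change of the labels in $B_x$ changes $\sigma^\ell$. This condition involves only the labels outside $B_x$. Hence $R_x$ commutes with $\eta_x$, as well as with the $P_\tau$. On the range of $1-R_x$, the operator $\eta_x$ commutes with every $P_\tau$. Therefore
$$\eta_x-\sum_\tau P_\tau\eta_xP_\tau=R_x\Big(\eta_x-\sum_\tau P_\tau\eta_xP_\tau\Big)R_x,$$
and it follows that
$$\Big|\operatorname{Tr}\rho H-\sum_\tau\pi_\tau\operatorname{Tr}\rho^\tau H\Big|\le2\sum_x\|\eta_x\|\operatorname{Tr}\rho R_x. \tag{7.1}$$

If $k\le1$, the right-hand side has mean at most $2\varepsilon|\Lambda|\le C\varepsilon\ell^{-a}|\Lambda|$. If $k\ge2$, Lemma 3.1(4) bounds $R_x$ by the indicator of $\{x\in\Gamma_{k-1}^{(3)}\}$. By Lemma 2.1, the mean of (7.1) is then at most
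$$C\varepsilon\big(w_{k-1}(\rho)+e^{-\ell/4}\big)|\Lambda|.$$

We turn to the entropy. By Lemma 3.1(1), at most $mq^{|\Gamma|}$ values of $\tau$ have a given set $\Gamma(\tau)=\Gamma$. Jensen's inequality and Lemma 2.1 give
$$-\sum_\tau\pi_\tau\log\pi_\tau\le C\sum_\tau\pi_\tau|\Gamma(\tau)|+\log\sum_\tau e^{-C|\Gamma(\tau)|}\le C\sum_\tau\pi_\tau|\Gamma(\tau)|+\log m+e^{-\ell}|\Lambda|.$$
Combine this with (2.1) and $T\le\varepsilon$. The lemma follows, since $e^{-\ell/4}$ and $1/|\Lambda|$ are both at most $C\ell^{-a}$. ∎

### 7.2. The free energy given the large contours

Fix $\tau$, and write $\Gamma=\Gamma(\tau)$ and $D^s=D^s(\tau)$. By Lemma 3.1(2), the marginal of $\rho^\tau$ on $D^s$ is supported in $\mathcal H^s_\ell(D^s)$. The same lemma shows that, for $x\in D^s$, the term $\Phi_x$ of $H$ agrees with the corresponding term of $H^s_{D^s}$ on the range of $P_\tau$.

For $x\in\Gamma$ we have $\Phi_x\ge1$. The operators $\eta_x$ which occur in none of the $H^s_{D^s}$ have $x\in\Gamma^{(1)}$. Finally, subadditivity gives
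$$\mathsf S(\rho^\tau)\le\sum_s\mathsf S\big((\rho^\tau)_{D^s}\big)+|\Gamma|\log q.$$
Together these facts yield
$$\mathcal F(\rho^\tau)\ge\sum_sF^s_\ell(D^s)+(1-C\delta)|\Gamma|-\sum_{x\in\Gamma^{(1)}}\|\eta_x\|.$$
Since $\partial D^s\subset\Gamma$, Proposition 5.1 turns this into
$$\mathcal F(\rho^\tau)\ge\sum_sf^s_\ell|D^s|+(1-C\delta)|\Gamma|-\sum_s|\Psi^s(D^s)|-C\sum_{x\in\Gamma^{(1)}}\|\eta_x\|. \tag{7.2}$$

### 7.3. Conclusion

Multiply (7.2) by $\pi_\tau$, sum over $\tau$ and take expectations. By Proposition 5.2 and Lemma 2.1, the last two terms cost at most $C\varepsilon(w_k(\rho)+\ell^{-a})|\Lambda|$.

For the first term, fix a phase $s$. As $|f^s_\ell|\le C\delta$, we have
$$\sum_{s'}f^{s'}_\ell|D^{s'}|\ge f^s_\ell|\Lambda|-C\delta|\Gamma|-\Delta_\ell\sum_{s'\ne s}|D^{s'}|.$$
Lemma 7.1 and the bound $\varepsilon\le\delta$ now give
$$\mathsf f(\rho)\ge f^s_k-\theta^s_k(\rho)\Delta_k+(1-C\delta)\,w_k(\rho)-C\varepsilon\big(w_{k-1}(\rho)+\ell_k^{-a}\big).$$
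Choosing $\delta$ so that $C\delta\le1/2$ proves (4.1). ∎

## 8. The examples

In both examples the classical energy is a sum of non-negative nearest-neighbor terms. We define $\Phi_x$ by sharing each term equally among the sets $B_x$ which contain its support. Multiplying $H$ and $T$ by a constant depending only on $d$ then gives (A1), and changes $\varepsilon$ by a constant factor.

*Proof of Corollary 1.3.* The labels are the two eigenvalues of $Z_x$. Both are phases, and $z=\pm1$. The nearest-neighbor terms are $1-Z_xZ_y$, and $\eta_x=-\lambda X_x-\xi_xZ_x$.

Conjugation by $\prod_xX_x$, together with the symmetry of the law of $\xi$, gives $f(h)=f(-h)$. So $-h^*$ also has the property in Theorem 1.2, and uniqueness forces $h^*=0$. Now apply (1.4). ∎

*Proof of Corollary 1.4.* Put $\zeta_u:=n_u-1\in\{-1,0,1\}$. The two interaction terms of (1.5) add up to
$$\frac12\sum_{\langle u,v\rangle}(\zeta_u+\zeta_v)^2-\Big(d-\frac U2\Big)\sum_u\zeta_u^2.$$
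Group the sites into cubes of side two. Treat each cube as a single site, labeled by the values of $\zeta$ on it.

The first sum vanishes on a box exactly when $\zeta_u=b(-1)^u$ there, for some $b\in\{0,1,-1\}$. Here $(-1)^u$ denotes the parity of $u$. These three patterns are the phases. Take
$$z:=\Big(\sum_u\zeta_u^2,\ \sum_u(-1)^u\zeta_u\Big),$$
with the sums taken over the cube. Its values on the phases are $(0,0)$ and $(2^d,\pm2^d)$, so (A2) holds. The hopping and the random potential form the even operators $\eta_x$. The model (1.5) corresponds to $h=(d-U/2,0)$.

Translation by one original lattice unit shows that $f(h_1,h_2)=f(h_1,-h_2)$. Uniqueness in Theorem 1.2 gives $h^*_2=0$. Set $U_c:=2(d-h^*_1)$ and apply (1.4) on the line $h_2=0$. ∎

## 9. Discussion and open problems

### 9.1. Strong quantum fluctuations

Theorem 1.2 answers Question 1.1 when the quantum terms are small compared with the cost of a domain wall. It does not cover every first-order quantum transition.

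For (1.1), we expect that for each $\lambda$ below the critical transverse field of the pure model, the ground state remains magnetized under sufficiently weak disorder. The classical counterpart, with temperature in place of $\lambda$, is a theorem of Ding–Liu–Xia [DLX24]. The quantum Potts model with many states is another natural target. Its ordered and disordered phases are product states in different bases, so it does not fit (A1).

### 9.2. The structure of the phases

Our argument bounds densities, and says nothing about correlations within a phase. No general statement on these is possible when $\dim\mathcal K_s>1$. When $\dim\mathcal K_s=1$, it would be interesting to prove that truncated correlations decay in the coexisting ground states, and to determine the rate.

### 9.3. Interfaces

Is the Dobrushin interface of (1.1) localized in the ground state when $d\ge4$ and the perturbation is weak? This would be a quantum analogue of [BGP23]. Our estimates are made per unit volume and do not detect a single interface.

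## References

[AGL12] M. Aizenman, R. L. Greenblatt and J. L. Lebowitz, *Proof of rounding by quenched disorder of first order transitions in low-dimensional quantum systems*, J. Math. Phys. 53 (2012), 023301.

[AM03] H. Araki and H. Moriya, *Equilibrium statistical mechanics of fermion lattice systems*, Rev. Math. Phys. 15 (2003), 93–198.

[AW90] M. Aizenman and J. Wehr, *Rounding effects of quenched randomness on first-order phase transitions*, Comm. Math. Phys. 130 (1990), 489–528.

[BGP23] M. Bassan, S. Gilboa and R. Peled, *Non-constant ground configurations in the disordered ferromagnet*, arXiv:2309.06437.

[BK88] J. Bricmont and A. Kupiainen, *Phase transition in the 3d random field Ising model*, Comm. Math. Phys. 116 (1988), 539–572.

[BK00] C. Borgs and R. Kotecký, *Low temperature phase diagrams of fermionic lattice systems*, Comm. Math. Phys. 208 (2000), 575–604.

[BKU96] C. Borgs, R. Kotecký and D. Ueltschi, *Low temperature phase diagrams for quantum perturbations of classical spin systems*, Comm. Math. Phys. 181 (1996), 409–446.

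[CZLZ25] Y. Chen, J. Zhou, R. Liu and H.-J. Zhou, *The stability of long-range order in disordered systems: a generalized Ding–Zhuang argument*, arXiv:2507.11445.

[DFF96] N. Datta, R. Fernández and J. Fröhlich, *Low-temperature phase diagrams of quantum lattice systems. I*, J. Stat. Phys. 84 (1996), 455–534.

[DLX24] J. Ding, Y. Liu and A. Xia, *Long range order for three-dimensional random field Ising model throughout the entire low temperature regime*, Invent. Math. 238 (2024).

[DZ24] J. Ding and Z. Zhuang, *Long range order for random field Ising and Potts models*, Comm. Pure Appl. Math. 77 (2024), 37–51.

[FFS84] D. S. Fisher, J. Fröhlich and T. Spencer, *The Ising model in a random magnetic field*, J. Stat. Phys. 34 (1984), 863–870.

[FRU01] J. Fröhlich, L. Rey-Bellet and D. Ueltschi, *Quantum lattice models at intermediate temperature*, Comm. Math. Phys. 224 (2001), 33–63.

[FV17] S. Friedli and Y. Velenik, *Statistical Mechanics of Lattice Systems*, Cambridge University Press, 2017.

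[GAL09] R. L. Greenblatt, M. Aizenman and J. L. Lebowitz, *Rounding of first order transitions in low-dimensional quantum systems with quenched disorder*, Phys. Rev. Lett. 103 (2009), 197201.

[GSC08] P. Goswami, D. Schwab and S. Chakravarty, *Rounding by disorder of first-order quantum phase transitions: emergence of quantum critical points*, Phys. Rev. Lett. 100 (2008), 015703.

[H84] J. E. Hirsch, *Charge-density-wave to spin-density-wave transition in the extended Hubbard model*, Phys. Rev. Lett. 53 (1984), 2327.

[I85] J. Z. Imbrie, *The ground state of the three-dimensional random-field Ising model*, Comm. Math. Phys. 98 (1985), 145–176.

[IM75] Y. Imry and S.-K. Ma, *Random-field instability of the ordered state of continuous symmetry*, Phys. Rev. Lett. 35 (1975), 1399.

[IW79] Y. Imry and M. Wortis, *Influence of quenched impurities on first-order phase transitions*, Phys. Rev. B 19 (1979), 3580.

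[JKK26] B. Jahnel, D. Kamecke and C. Külske, *Lattice random-field Widom–Rowlinson models*, arXiv:2605.18744.

[LR73] E. H. Lieb and M. B. Ruskai, *Proof of the strong subadditivity of quantum-mechanical entropy*, J. Math. Phys. 14 (1973), 1938–1941.

[PS75] S. A. Pirogov and Ya. G. Sinai, *Phase diagrams of classical lattice systems*, Theoret. Math. Phys. 25 (1975), 1185–1192.

[S98] T. Senthil, *Properties of the random-field Ising model in a transverse magnetic field*, Phys. Rev. B 57 (1998), 8375.

[T13] Á. Timár, *Boundary-connectivity via graph theory*, Proc. Amer. Math. Soc. 141 (2013), 475–480.

[YL24] C. Yin and A. Lucas, *Robust symmetry breaking in gapless quantum magnets*, preprint, 2024.

[Z84] M. Zahradník, *An alternate version of Pirogov–Sinai theory*, Comm. Math. Phys. 93 (1984), 559–581.
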